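\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\CN}{\mathsf{C}_N}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
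\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}

\title[Generation of chaos and collisional kinetic equations]{Generation of chaos and the Lenard--Balescu and Landau limits of particle systems with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $N$ Newtonian particles in three dimensions with mean-field pair interactions. Their positions are perturbed by a Brownian noise whose diffusivity $\sigma$ tends to zero and may be a small negative power of $N$. No noise acts on the velocities. We show that on the kinetic time scale the empirical velocity distribution converges to the solution of the nonlinear Lenard--Balescu equation when the potential is smooth. For the Coulomb potential without truncation, it converges to the solution of the Landau equation, with Coulomb logarithm $\log(1/\sigma)$. The data may be far from equilibrium, and convergence lasts as long as the limit is regular and Penrose stable. For repulsive Coulomb particles with positive, isotropic data of Gaussian decay, this covers all kinetic times. The proof uses functional inequalities which are uniform in $N$ to show that entropy dissipation keeps regenerating chaos. The case $\sigma=0$ remains open.
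\end{abstract}
\maketitle

\section{Introduction}
Consider $N$ particles on the torus $\T^3=(\R/2\pi\Z)^3$, with positions $X_N=(x_1,\dots,x_N)$ and velocities $V_N=(v_1,\dots,v_N)$ governed by
\begin{equation}\label{eq:SDE}
dx_j^t=v_j^t\,dt+\sqrt{2\sigma}\,dW_j^t,\qquad dv_j^t=E_j^t\,dt,\qquad E_j\coloneqq-\frac1N\sum_{n\ne j}\nabla\g(x_j-x_n).
\end{equation}
Here $\g(x)=\sum_{k\in\Z^3\setminus\{0\}}\hat\g(k)e^{\ii k\cdot x}$ is a real even potential, and the $W_j$ are independent Brownian motions. For $\sigma=0$ these are Newton's equations. The initial positions and velocities are all independent, the former uniform and the latter with a Schwartz probability density $f^0$.

Such a state is stationary for the Vlasov equation. Kinetic theory predicts that the empirical velocity distribution $\nu_N^t\coloneqq\frac1N\sum_j\delta_{v_j^t}$ nevertheless moves, on a time scale essentially proportional to $N$, through correlations of size $1/N$. Its motion should be described by the equation of Lenard and Balescu \cite{Len,Bal} or, for Coulomb forces, by that of Landau \cite{Lan}. Deriving these equations from particle dynamics is a long-standing problem; see \cite{Spo}.

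The results we know of fall into four groups.
\begin{itemize}
\item Consistency results identify the collision operator before it has had an effect of order one \cite{BPS,Due,DSR}. In \cite{DSR}, times $N^r$ with $r<1/4$ are reached in a linear setting near equilibrium.
\item The kinetic time is reached for truncations of the BBGKY hierarchy \cite{VW,DLB}.
\item A linear Landau equation is obtained for a tagged particle in a free gas \cite{BLB}.
\item The Landau equation is derived from Kac-type processes \cite{FW,Tab}, whose generator already contains the collision kernel.
\end{itemize}
For three-dimensional Coulomb particles without noise, the linearized Vlasov equation near equilibrium is derived in \cite{DJ}, while the nonlinear mean-field limit is itself open \cite{NN}.

In this paper we derive both nonlinear equations, on the kinetic time scale, from the full dynamics \eqref{eq:SDE} with $\sigma=\sigma_N\to0$. Adding a noise which is absent from the limit equation follows the approach of Olla, Varadhan, and Yau \cite{OVY} to the Euler equations; compare also \cite{ST} in wave turbulence. We treat two families of potentials. In each, the kinetic time is $\tau=\Lambda t/N$.
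\begin{enumerate}
\item[(S)] \emph{Smooth case.} Here $\hat\g(k)=\phi(\ell k)$, where $\phi\not\equiv0$ is a real radial Schwartz function. The range $\ell=\ell_N$ satisfies $\ell^3\le\sigma$ and $\sigma/\ell\to0$. We set $\Lambda\coloneqq\ell^{-4}$.
\item[(C)] \emph{Coulomb case.} Here $\hat\g(k)=\lambda|k|^{-2}$, with $\lambda\neq0$ fixed. We set $\Lambda\coloneqq\log(1/\sigma)$.
\end{enumerate}
In case (S) the box is large compared with the range. The displacement $\sqrt{\sigma\ell}$ caused by the noise during an encounter is small compared with the range.

\subsection{Dielectric functions and collision operators}
Let $\nu$ be a finite measure on $\R^3$ and $\hat\nu(\xi)\coloneqq\int e^{-\ii\xi\cdot v}d\nu$. For $\omega\in\mathbb S^2$, let $\nu_\omega$ be the image of $\nu$ under $v\mapsto\omega\cdot v$. The dielectric function with coupling $c\in\R$ is
\begin{equation}\label{eq:eps}
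\ep_{\omega,c}[\nu](z)\coloneqq1-c\int\frac{d\nu_\omega(u)}{(u-z)^2}=1+c\int_0^\infty se^{\ii zs}\hat\nu(s\omega)\,ds,\qquad\Im z>0.
\end{equation}
Both kinetic equations have the form
\begin{equation}\label{eq:kin}
\partial_\tau f=\div\int_{\R^3}B(v,v-v_*)\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)\,dv_*.
\end{equation}
The Lenard--Balescu kernel, for case (S), and the Landau kernel, for case (C), are respectively
\begin{equation}\label{eq:B}
B(v,w)=\pi\int_{\R^3}\frac{p\otimes p\ \phi(p)^2\,\delta(p\cdot w)}{\big|\ep_{\frac p{|p|},\phi(p)}[f](\frac{p\cdot v}{|p|}+\ii0)\big|^2}\,dp,
\qquad
B(v,w)=\frac{\pi^2\lambda^2}{|w|}\Big(\mathrm{Id}-\frac{w\otimes w}{|w|^2}\Big).
\end{equation}

It is useful to embed these in a larger family. Let $P_y(u)\coloneqq y/(\pi(u^2+y^2))$ and $P_0\coloneqq\delta$. To a triple $(\omega,c,y)$ we attach two functions of one variable, which we call \emph{profiles}:
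\begin{equation}\label{eq:prof}
\Ac\coloneqq P_y*\frac{P_y*\nu_\omega}{|\ep_{\omega,c}[\nu](\cdot+\ii y)|^2},\qquad
\Dc\coloneqq\frac{(P_{2y}*\nu_\omega)'}{|\ep_{\omega,c}[\nu](\cdot+2\ii y)|^2}.
\end{equation}
Given a measure $\m$ on such triples, put
\begin{equation}\label{eq:Q}
\Qc_\m[\nu]h\coloneqq\div(A\nabla h-Dh),\qquad A(v)\coloneqq\int\omega\otimes\omega\,\Ac(\omega\cdot v)\,d\m,\qquad D(v)\coloneqq\int\omega\,\Dc(\omega\cdot v)\,d\m.
\end{equation}
Then \eqref{eq:kin} reads $\partial_\tau f=\Qc_{\m_\infty}[f]f$. In case (S), $\m_\infty$ is the image of $\pi|p|\phi(p)^2dp$ under $p\mapsto(p/|p|,\phi(p),0)$. In case (C), $\m_\infty=\pi\lambda^2d\omega\otimes\delta_0\otimes\delta_0$. The particle system will produce the measure
\begin{equation}\label{eq:mN}
\m_N\coloneqq\frac\pi\Lambda\sum_{k\neq0}|k|\,\hat\g(k)^2\,\delta_{(k/|k|,\ \hat\g(k),\ \sigma|k|)}.
\end{equation}

Let $\mathcal K$ be the closure of $\{(p/|p|,\phi(p)):p\ne0\}$ in case (S), and of $\{(k/|k|,\hat\g(k)):k\in\Z^3\setminus\{0\}\}$ in case (C). Write $\jp v=(1+|v|^2)^{1/2}$, and let $\Xc_s$ be the space with norm
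\[
\|h\|_s^2\coloneqq\sum_{|\alpha|\le s}\big\|\jp v^{2(s+2-|\alpha|)}\partial^\alpha h\big\|_{L^2}^2 .
\]

\begin{mydef}
A \emph{stable solution} on $[0,T]$ is a solution $f\in C([0,T];\Xc_{10})$ of \eqref{eq:kin}, consisting of probability densities, which satisfies the Penrose condition
\begin{equation}\label{eq:Pen}
\inf\big\{|\ep_{\omega,c}[f^\tau](z)|:\ \tau\in[0,T],\ (\omega,c)\in\mathcal K,\ \Im z>0\big\}>0.
\end{equation}
\end{mydef}

\subsection{Entropy, Fisher information, and generation of chaos}\label{ssec:idea}
A Gr\"onwall argument on the Vlasov time scale cannot carry the initial independence up to times of order $N$. Our starting point is the idea of Rosenzweig and Serfaty \cite{RS}, developed there for overdamped dynamics. One reads the entropy dissipation as a Fisher information relative to a reference measure which is modulated by the macroscopic state. A logarithmic Sobolev inequality (LSI) for that measure, uniform in $N$, then makes the dynamics generate chaos.

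Here the modulation is by the whole vector of velocities. Let $f_N^t$ be the joint density of $(X_N^t,V_N^t)$, and let $\bar f_N^t$ be its average over $X_N$. Under $\bar f_N^t$ the velocities have their true law, and the positions are independent and uniform. The LSI on the circle tensorizes \cite{BGL}, so
\begin{equation}\label{eq:LSI}
H(t)\coloneqq\int f_N^t\log\frac{f_N^t}{\bar f_N^t}\le\frac12I(t),\qquad I(t)\coloneqq\int|\nabla_{X_N}\log f_N^t|^2f_N^t .
\end{equation}
Neither quantity is divided by $N$. By Liouville's theorem, $\int f_N\log f_N$ decreases at the rate $\sigma I$, whatever the force. We will see that it can drop only by an amount of order $N$, up to powers of $\sigma$. On a time interval of length $N$, the averages of $I$ and $H$ are therefore bounded by a power of $1/\sigma$. This is the precision needed to see correlations of size $1/N$.

The Fisher information also controls the Coulomb singularity, through a many-particle Hardy inequality which is again uniform in $N$. What it does not exclude is a short burst of macroscopic inhomogeneity. Ruling this out is one role of the Penrose condition.

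\subsection{Main result}
Let $\mu_N^t\coloneqq\frac1N\sum_j\delta_{(x_j^t,v_j^t)}$.

\begin{thm}\label{thm:main}
There is an absolute constant $a>0$ with the following property. Assume \textup{(S)} or \textup{(C)}, with $\sigma\to0$ and $\sigma\ge N^{-a}$. Let $f$ be a stable solution of \eqref{eq:kin} on $[0,T]$ with Schwartz initial datum $f^0$. Then
\begin{equation}\label{eq:main}
\sup_{0\le\tau\le T}\big\|\nu_N^{N\tau/\Lambda}-f^\tau\big\|_{H^{-6}(\R^3)}\longrightarrow0\qquad\text{in probability as }N\to\infty.
\end{equation}
Moreover, for each $\tau\le T$, the measure $\mu_N^{N\tau/\Lambda}$ converges weakly in probability to $(2\pi)^{-3}f^\tau(v)\,dx\,dv$.
\end{thm}

By exchangeability, the last assertion is propagation of chaos on the kinetic time scale.

\begin{remark}
The theorem does not cover $\sigma=0$, and $a$ is small and not optimized. Although the noise is negligible over one Vlasov time, it mixes the positions many times over one kinetic time, and the proof depends on this. In case (C) it also sets the short-distance end of the Coulomb logarithm. On the other hand, the velocities change only through the pair forces. The collision kernel and its dynamical screening are outcomes of the proof.
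\end{remark}

The probabilistic part of the theorem is the following proposition. Abbreviate $\ep_k\coloneqq\ep_{k/|k|,\hat\g(k)}$ and $\hat\mu^t(k,\xi)\coloneqq\int e^{-\ii k\cdot x-\ii\xi\cdot v}d\mu_N^t$. Given $\kappa>0$, consider the condition
\begin{equation}\label{eq:margin}
|\ep_k[\nu](z)|\ge\kappa\qquad\text{for all }k\ne0\text{ and }\Im z\ge\sigma|k|/4 .
\end{equation}
Let $t_*$ be the infimum of the times at which $\nu_N^t$ violates it, capped at $N$.

\begin{prop}\label{prop:approx}
There is an absolute constant $b>0$ such that the following holds for all sufficiently small absolute $a$ and every $\kappa>0$. With probability tending to one, for all $t\le t_*$, $k\neq0$, and $\xi\in\R^3$,
\begin{equation}\label{eq:approx}
\Big\|\nu_N^t-f^0-\frac\Lambda N\int_0^t\Qc_{\m_N}[\nu_N^s]\nu_N^s\,ds\Big\|_{H^{-4}}\le N^{-b},\qquad|\hat\mu^t(k,\xi)|\le N^{-b}\jp{k,\xi}.
\end{equation}
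\end{prop}

\subsection{Applications}
Every Schwartz probability density satisfying the Penrose condition generates a stable solution for a positive time; see Remark \ref{rem:local}. For the Lenard--Balescu equation, well-posedness is due to Duerinckx and Winter \cite{DW}. Thus Theorem \ref{thm:main} requires neither a weak potential nor data near equilibrium.

In case (C) the pair potential behaves like $q/|x|$ with $q=2\pi^2\lambda/N$, and the number density is $n=N/(2\pi)^3$. In the original time variable, the coefficient of the Landau operator is $\pi^2\lambda^2\Lambda/N=2\pi nq^2\Lambda$, which is the value used in plasma physics. In this case we also obtain a global statement.

\begin{cor}
Assume \textup{(C)} with $\lambda>0$ and $N^{-a}\le\sigma\to0$. Let $f^0$ be Schwartz, positive, radial, and bounded by a multiple of a Gaussian. Then \eqref{eq:main} holds for every $T<\infty$, where $f$ is the solution of the Landau equation.
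\end{cor}
\begin{proof}
Guillen and Silvestre \cite{GS} show that data bounded by a Gaussian yield a global smooth solution, which is positive and Schwartz for $\tau>0$. By uniqueness of bounded solutions \cite{Fou}, it is radial, and near $\tau=0$ it agrees with the solution of Remark \ref{rem:local}.

For radial $f$ we have $f_\omega'(u)=-2\pi uf(|u|)$. If $c>0$, then $\Im\ep(u+\ii0)=-\pi cf_\omega'(u)$ vanishes only at $u=0$, and there $\ep>1$. Also $\ep\to1$ at infinity. By the argument principle, $\ep$ has no zero in the closed upper half-plane. For $c=0$ we have $\ep\equiv1$. Compactness gives \eqref{eq:Pen}.
\end{proof}

For nonradial data and either sign of $\lambda$, condition \eqref{eq:Pen} holds if $|\lambda|$ is small in terms of $\sup_\tau\|f^\tau\|_{10}$.

\subsection{Organization of the paper}
Section \ref{sec:main} deduces Theorem \ref{thm:main} from Proposition \ref{prop:approx} by a deterministic argument. Section \ref{sec:chaos} contains the estimates based on Fisher information. Section \ref{sec:avg} identifies the pair correlations and proves Proposition \ref{prop:approx}, using an integral equation which is solved in the appendix.

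Constants $C,c_0>0$ may depend on the data but not on $N$, and exponents denoted by $C$ are absolute. The symbol $\CN$ stands for a quantity of the form $CN^{Ca}$, which may change from line to line. It absorbs fixed powers of $1/\sigma$ and $1/\ell$. The number $a$ is chosen last, and $N$ is always large.

\section{Proof of the main theorem}\label{sec:main}
We first record three properties of $\m_N$. The third is a discrete form of the gain of regularity obtained by averaging over directions, which is also used in \cite{DW}.

\begin{lemma}\label{lem:m}
\begin{enumerate}[(i)]
\item The finite measures $\m_N/(1+y)$ converge weakly to $\m_\infty$.
\item Let $N\le\infty$ be large and $\theta\in(0,1]$. Either $\m_N(\omega\in S,\ y\le1)\ge c_0\theta^2$ for every spherical cap $S$ of radius $\theta$, or $\int_{y\le1}y\,\omega\otimes\omega\,d\m_N\ge c_0\theta^2\,\mathrm{Id}$.
\item For each integer $j\ge0$ we have $\|h_\omega\|_{H^j}\le C\|\jp v^2h\|_{H^j}$. For each $\eta>0$ and all large $N\le\infty$,
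\[
\int\|h_\omega\|_{H^j}^2\frac{d\m_N}{1+y}\le\eta\|\jp v^2h\|_{H^j}^2+C_\eta\|h\|_{L^1}^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In case (S), (i) is the convergence of a Riemann sum. The first alternative in (ii) holds for $\theta\ge C\ell$. Otherwise the integral in (ii) is at least $c_0\sigma/\ell\ge c_0\ell^2$.

In case (C), each dyadic shell in $1\ll|k|\ll1/\sigma$ carries asymptotically the same mass, uniformly spread in angle. The remaining shells contribute $o(1)$ to $\m_N/(1+y)$. This gives (i). If $\theta\ge\sqrt\sigma$, counting lattice points with $C\sigma^{-1/2}\le|k|\le\sigma^{-1}$ gives the first alternative in (ii). Otherwise the shell $|k|\sim1/\sigma$ contributes $c_0/\Lambda\ge c_0\theta^2$ to the integral. For $N=\infty$, the first alternative always holds.

For (iii), the Fourier transform of $h_\omega$ is $s\mapsto\hat h(s\omega)$, and
\[
|\hat h(s\omega)|^2\le C\sum_{|\beta|\le2}\int_{B(s\omega,1)}|\partial^\beta\hat h|^2 .
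\]
A given point lies in $B(s\omega,1)$ only for $s$ in an interval of length $2$, which proves the first bound. If $|s|\ge R$, then $\omega$ must moreover lie in two caps of radius $C/R$. By (i), their mass is uniformly small when $R$ and $N$ are large. For $|s|\le R$, use $|\hat h|\le\|h\|_{L^1}$.
\end{proof}

Let $4\kappa$ be the infimum in \eqref{eq:Pen}. For each $N$, fix an arbitrary realization satisfying \eqref{eq:approx}. It suffices to prove convergence along every such sequence. In this section we write $\nu^\tau$ for $\nu_N^{N\tau/\Lambda}$.

For $\tau\le\Lambda t_*/N$, let $h=h_N$ solve the \emph{linear} equation
\begin{equation}\label{eq:lin}
\partial_\tau h=\Qc_{\m_N}[\nu^\tau]h,\qquad h^0=f^0 .
\end{equation}
For fixed $N$, the coefficients $A\ge0$ and $D$ have bounded derivatives of all orders. Hence $h^\tau$ is a Schwartz probability density. Fix a small $\delta>0$, and let $\tau_N\le\min(T,\Lambda t_*/N)$ be the largest time up to which
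\begin{equation}\label{eq:boot}
\|h^\tau-f^\tau\|_{10}\le\delta,\qquad\|\nu^\tau-h^\tau\|_{H^{-6}}\le N^{-b/2}.
\end{equation}
We work on $[0,\tau_N]$ and improve both inequalities.

\smallskip\emph{Step 1: the profiles.} Test $\nu-h$ against $\chi(v/R)e^{-\ii\xi\cdot v}$ and $\chi(v/R)$, where $\chi$ is a cutoff and $R=N^{b/5}$. Since $h$ has bounded first moment, we obtain $|\hat\nu-\hat h|(\xi)\le C\jp\xi^6N^{-b/5}$. If $a$ is small compared with $b$, it follows that
\begin{equation}\label{eq:close}
\sup_\omega\sup_{y\ge\sigma/4}\|P_y*(\nu_\omega-h_\omega)\|_{H^{12}}\le\CN N^{-b/5}\to0 .
\end{equation}
By \eqref{eq:eps}, $\ep[\nu](\cdot+\ii y)-1$ is linear in $\nu$, with $H^j$ norm at most $C\|P_y*\nu_\omega\|_{H^{j+1}}$. For small $\delta$, the measure $\nu^\tau$ therefore satisfies \eqref{eq:margin} with $2\kappa$ in place of $\kappa$. In particular $\tau_N<\Lambda t_*/N$.

The functions $h_\omega$ are bounded in $H^{10}$. Sobolev embedding and the usual product and composition estimates now give, for the profiles of $\nu$,
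\begin{equation}\label{eq:profb}
\begin{aligned}
\|\partial^j\Ac\|_{L^\infty}+\|\partial^j\Dc\|_{L^\infty}&\le C/(1+y),&&0\le j\le8,\\
\|\partial^j\Ac\|_{L^2}+\|\partial^j\Dc\|_{L^2}&\le C(1+\|h_\omega\|_{H^{12}})/(1+y),&&9\le j\le11.
\end{aligned}
\end{equation}
For $y\ge1$, the decay in $y$ comes directly from the bounds on $P_y$ and its derivatives. Thus $A$ and $D$ are bounded in $C^8$, uniformly in $N$.

\smallskip\emph{Step 2: ellipticity.} We claim that
\begin{equation}\label{eq:ell}
A(v)\ge c_0\jp v^{-4}\,\mathrm{Id}.
\end{equation}
A probability density bounded in $\Xc_{10}$ exceeds $c_0$ on some ball $B(v_0,c_0)$ with $|v_0|\le C$. Since $|\ep|\le C$, we have $\Ac\ge c_0P_{2y}*\nu_\omega$. By \eqref{eq:boot} and \eqref{eq:close}, for $y\le1$,
\[
\Ac(\omega\cdot v)\ge c_0\indic_{|\omega\cdot(v-v_0)|\le c_0}+c_0\,y\jp v^{-2}.
\]
Given a unit vector $e$, there is a cap of radius $\theta=c_1/\jp v$, with $c_1>0$ fixed, on which the indicator equals one and $|\omega\cdot e|\ge\theta$. Either alternative of Lemma \ref{lem:m}(ii) then gives \eqref{eq:ell}.

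\smallskip\emph{Step 3: an energy estimate.} Let $|\alpha|=p\le11$, $\psi=\partial^\alpha h$, and $w=\jp v^{2(13-p)}$. Then
\begin{gather*}
\frac12\frac d{d\tau}\|w\psi\|_{L^2}^2=-\int\nabla(w^2\psi)\cdot(A\nabla\psi-D\psi+J),\\
J\coloneqq\sum_{0<\beta\le\alpha}\binom\alpha\beta\big(\partial^\beta A\,\nabla\partial^{\alpha-\beta}h-\partial^\beta D\,\partial^{\alpha-\beta}h\big).
\end{gather*}
The terms without $J$ contribute at most $-\frac12\int w^2A\nabla\psi\cdot\nabla\psi+C\|w\psi\|_{L^2}^2$.

Since $\Ac\ge0$, we have $|\Ac'|^2\le2\|\Ac''\|_{L^\infty}\Ac$. This yields Oleinik's inequality $|\partial_jA\,\xi\cdot\zeta|\le C(A\xi\cdot\xi)^{1/2}|\zeta|$. The terms containing a first derivative of $A$ are therefore absorbed at the cost $C\|h\|_{11}^2$.

Let $J'$ be the rest of $J$. By \eqref{eq:ell}, it is absorbed at the further cost $C\|w\jp v^2J'\|_{L^2}^2$. Every term of $J'$ has at most $p-1$ derivatives on $h$. Hence those with $|\beta|\le8$ have weighted norm at most $C\|h\|_{11}$. For $|\beta|\ge9$ we use \eqref{eq:profb} and
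\begin{equation}\label{eq:ridge}
\|\varphi(\omega\cdot v)\,\Psi(v)\|_{L^2(\R^3)}\le C\|\varphi\|_{L^2(\R)}\|\Psi\|_{H^1(\R^3)} .
\end{equation}
Here $\Psi$ is a derivative of $h$ of order at most $3$, with a weight at most $\jp v^{10}$, so that $\|\Psi\|_{H^1}\le C\|h\|_{10}\le C$. Summing over $\alpha$,
\[
\frac d{d\tau}\|h\|_{11}^2+c_0\|\jp v^2\nabla^{12}h\|_{L^2}^2\le C(1+\|h\|_{11}^2)+C\int\|h_\omega\|_{H^{12}}^2\frac{d\m_N}{1+y}.
\]
Lemma \ref{lem:m}(iii) absorbs the last term. We conclude that $\|h^\tau\|_{11}\le C$ on $[0,\tau_N]$.

\smallskip\emph{Step 4: comparison of $\nu$ and $h$.} The adjoint of \eqref{eq:lin} propagates $H^6$ with a constant depending only on $T$ and the $C^8$ norms of $A,D$. To see this, repeat Step 3 without weights, and integrate the terms of $J'$ by parts. By duality, \eqref{eq:lin} propagates $H^{-6}$.

Let $\mathcal R^\tau$ be the expression inside the norm in \eqref{eq:approx}. Then $\nu-h-\mathcal R$ solves \eqref{eq:lin} with zero initial datum and source $\Qc_{\m_N}[\nu]\mathcal R$. This source is $O(N^{-b})$ in $H^{-6}$. Hence $\|\nu^\tau-h^\tau\|_{H^{-6}}\le CN^{-b}$.

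\smallskip\emph{Step 5: the limit.} Extend $h_N$ to be constant after $\tau_N$. The sequence is bounded in $\Xc_{11}\Subset\Xc_{10}$ and uniformly Lipschitz in time with values in $L^2$. Along a subsequence, $\tau_N\to\tau_\infty$ and $h_N\to h_\infty$ in $C([0,T];\Xc_{10})$. The profiles of $h_\infty$ are continuous in $(\omega,c,y)\in\mathcal K\times[0,1]$. By \eqref{eq:close}, \eqref{eq:profb}, and Lemma \ref{lem:m}(i), $h_\infty$ solves \eqref{eq:kin} on $[0,\tau_\infty]$.

Put $\psi=h_\infty-f$. The profiles of the two solutions differ in $L^2$ by at most $C\|\psi_\omega\|_{H^1}$. Arguing as in Step 3, with \eqref{eq:ell} and \eqref{eq:ridge},
\[
\frac d{d\tau}\|\jp v^4\psi\|_{L^2}^2+c_0\|\jp v^2\nabla\psi\|_{L^2}^2\le C\|\jp v^4\psi\|_{L^2}^2+C\int\|\psi_\omega\|_{H^1}^2\,d\m_\infty .
\]
Lemma \ref{lem:m}(iii) and Gr\"onwall's lemma give $\psi=0$.

Thus $\sup_{\tau\le\tau_N}\|h_N^\tau-f^\tau\|_{10}\to0$. For large $N$ both inequalities in \eqref{eq:boot} are strict, so $\tau_N=T$ and \eqref{eq:main} follows. The second bound in \eqref{eq:approx} gives the convergence of $\mu_N$. This proves Theorem \ref{thm:main}.

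\begin{remark}\label{rem:local}
Suppose only that $f^0$ satisfies the Penrose condition, and use $f^0$ in place of $f^\tau$ in \eqref{eq:boot}. Steps 1--4 are unchanged, and equicontinuity in $\Xc_{10}$ gives $\liminf\tau_N>0$. The limit $h_\infty$ is then a stable solution on a nontrivial interval.
\end{remark}

\section{Uniform functional inequalities and generation of chaos}\label{sec:chaos}
In case (C), $\g-2\pi^2\lambda/|x|$ is smooth near $0$. Fix a radial $\chi\in C_c^\infty(B_1)$, equal to one near $0$, with $\int\chi(x)|x|^{-1}dx=0$. For $0<r\le1$ set
\[
\g_r(x)\coloneqq\g(x)-2\pi^2\lambda\,\chi(x/r)/|x| .
\]
Then $\hat\g_r(k)=\hat\g(k)\vartheta(rk)$, where $\vartheta$ is the Fourier transform of the test function $\delta+\Delta(\chi/4\pi|x|)$. In case (S), set $\g_r\coloneqq\g$. In both cases, provided $r\le\ell$ in case (S), we have for each fixed $m$
\begin{equation}\label{eq:gr}
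|\g_r(x)|\le\frac{\CN}{|x|},\qquad|\hat\g_r(k)|\le\frac{\CN}{|k|^2\jp{rk}^m},\qquad|\hat\g(k)-\hat\g_r(k)|\le C\min(r^2,|k|^{-2}).
\end{equation}
We run the dynamics with the smooth potential $\g_*\coloneqq\g_{r_N}$, where $r_N\le1/N$. All estimates are independent of $r_N$, and Remark \ref{rem:reg} removes this regularization.

\subsection{A many-particle Hardy inequality}
The next proof splits each variable into its mean and its fluctuation, as is customary for Bose gases; see for instance \cite{Pic}.

\begin{lemma}\label{lem:hardy}
Let $O=B(x_0,2r)$ with $r\le1$, or let $O=\T^3$ and $r=1$. Suppose that $h_1,\dots,h_n$ have zero mean on $O$ and satisfy $|h_j(x)|\le|x-x_0|^{-1}$. Then for $\Psi\in H^1(O^n)$,
\[
\int_{O^n}\Big|\sum_{j=1}^nh_j(x_j)\Big|^2\Psi^2\le Cn\int_{O^n}\big(r^{-2}\Psi^2+|\nabla\Psi|^2\big).
\]
\end{lemma}
\begin{proof}
Let $p_j$ denote averaging in $x_j$, and let $q_j=1-p_j$. The Poincar\'e and Hardy inequalities give $\|q_j\Psi\|\le Cr\|\nabla_j\Psi\|$ and $\|h_jq_j\Psi\|\le C\|\nabla_j\Psi\|$. Hence $\|\sum h_jq_j\Psi\|^2\le Cn\|\nabla\Psi\|^2$.

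The operator $h_jp_j$ has norm at most $C/r$. Since $h_j$ has zero mean, $h_jp_j=q_jh_jp_j$. For $j\ne l$ it follows that $\langle h_jp_j\Psi,h_lp_l\Psi\rangle=\langle h_jp_jq_l\Psi,h_lp_lq_j\Psi\rangle$. Therefore
\[
\Big\|\sum_jh_jp_j\Psi\Big\|^2\le Cr^{-2}\Big(n\|\Psi\|^2+n\sum_j\|q_j\Psi\|^2\Big).\qedhere
\]
\end{proof}

We call a vector field $\bu=(\bu_1,\dots,\bu_N)$ in the position variables \emph{admissible} if
\[
\bu_j=\frac1{N^2}\sum_{n\ne j}h(x_n,x_j,v_n),\qquad\int_{\T^3}h(x,x',v)\,dx=0,\qquad|h(x,x',v)|\le\frac1{|x-x'|}.
\]
It has \emph{range} $r$ if $h=0$ for $|x-x'|\ge2r$. Apply Lemma \ref{lem:hardy} to $\Psi=(f_N^t)^{1/2}$, with $x_j$ and $V_N$ frozen, and sum over $j$. For admissible $\bu$, this gives
\begin{equation}\label{eq:u2}
\E|\bu^t|^2\le C\,\frac{1+I(t)}{N^2}.
\end{equation}

To integrate by parts along trajectories, we use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Below, $\div\bu$ and $\nabla\log f_N$ refer to the variables $X_N$.

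\begin{lemma}\label{lem:rev}
If $\bu$ is smooth and bounded, with bounded derivatives, then for $t\le N$,
\[
\int_0^t\div\bu\,ds=-\int_0^t\bu\cdot\nabla\log f_N\,ds+\Mc^t,\qquad\E\sup_{s\le t'\le t}|\Mc^{t'}-\Mc^s|^2\le\frac C\sigma\int_s^t\E|\bu|^2 .
\]
\end{lemma}
\begin{proof}
The drift is Lipschitz. It is also divergence free, so $f_N$ and $\nabla_{X_N}f_N$ are square integrable in space-time. Under these conditions, the theorem of Haussmann and Pardoux \cite{HP} says that the process reversed from time $N$ is again a diffusion. Its positions obey
\[
d\overleftarrow X_N=(-V_N+2\sigma\nabla\log f_N)\,ds+\sqrt{2\sigma}\,d\overleftarrow W,
\]
where $\overleftarrow W$ is a Brownian motion. The backward and forward It\^o integrals of $\bu$ against $dX_N$ differ by $2\sigma\int\div\bu$. In this difference the terms $\bu\cdot V_N$ cancel. We obtain the identity, with $-\sqrt{2\sigma}\Mc$ equal to the sum of the stochastic integrals of $\bu$ against $W$ and $\overleftarrow W$. Doob's inequality gives the bound.
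\end{proof}

\subsection{The Fisher information on the kinetic time scale}
Let $m^t\coloneqq\int\jp v\,d\nu_N^t$.

\begin{prop}\label{prop:fisher}
Uniformly in $k\ne0$ and $\xi\in\R^3$,
\begin{equation}\label{eq:fisher}
\frac1N\int_0^N(H+I)\,dt\le\CN,\qquad\E\sup_{t\le N}m^t\le\CN,\qquad\int_0^N\E|\hat\mu^t(k,\xi)|^2dt\le\CN .
\end{equation}
\end{prop}
\begin{proof}
For smooth $\varphi$ with bounded derivatives,
\begin{equation}\label{eq:slow}
\frac d{dt}\int\varphi\,d\nu_N^t=\div\bu,\qquad\bu_j=\frac1{N^2}\sum_{n\ne j}\nabla\varphi(v_n)\,\g_*(x_n-x_j).
\end{equation}
For $\varphi=\jp v$, the field $\bu/\CN$ is admissible. Put $\bar I\coloneqq\frac1N\int_0^NI$. Integration by parts and \eqref{eq:u2} give $\E m^N\le\CN(1+\bar I)$.

On the other hand, the entropy inequality is
\[
\int f_N^N\log f_N^N+\sigma N\bar I\le\int f_N^0\log f_N^0\le CN.
\]
Comparison with a product of exponential densities gives $\int f_N^t\log f_N^t\ge-N(C+3\log\E m^t)$. Hence $\bar I$ is finite and $\sigma\bar I\le C+3\log(\CN(1+\bar I))$. This and \eqref{eq:LSI} prove the first bound. The second follows from \eqref{eq:slow}, \eqref{eq:u2}, and Lemma \ref{lem:rev}.

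Under $\bar f_N^t$, Hoeffding's inequality gives $\E\exp(N|\hat\mu(k,\xi)|^2/8)\le2$. By the Donsker--Varadhan inequality, $N\E|\hat\mu^t(k,\xi)|^2\le8(H(t)+1)$ under $f_N^t$. This proves the third bound.
\end{proof}

\begin{remark}\label{rem:reg}
Fix $N$ and $R$, and stop the process when $m^t$ reaches $R$. By Girsanov's theorem, the law of the position paths has a density with respect to that of independent Brownian motions, with $L^2$ norm bounded independently of $r_N$. Brownian motions in dimension three do not meet. By \eqref{eq:fisher}, the probability that two particles come within distance $r_N$ before time $N$ thus tends to zero with $r_N$. Until that happens, the forces of $\g_*$ and $\g$ agree. So \eqref{eq:SDE} is well defined for the Coulomb force, and we may choose $r_N$ so that the two dynamics coincide on $[0,N]$ with probability at least $1-1/N$.
\end{remark}

Write $\rho_k\coloneqq\hat\mu(k,0)$ and $\gamma\coloneqq\sigma|k|^2$, and define
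\[
\Ec(k,\xi)\coloneqq\frac1N\sum_jE_j\,e^{-\ii k\cdot x_j-\ii\xi\cdot v_j}.
\]
For $k\ne0$, It\^o's formula gives, with $u=t-s$,
\begin{gather}
\hat\mu^t(k,\xi)=S^t(k,\xi)-\ii\int_0^te^{-\gamma u}(\xi+uk)\cdot\Ec^s(k,\xi+uk)\,ds,\label{eq:duh}\\
S^t(k,\xi)\coloneqq e^{-\gamma t}\hat\mu^0(k,\xi+tk)-\frac{\ii\sqrt{2\sigma}}N\sum_j\int_0^te^{-\gamma u-\ii k\cdot x_j^s-\ii(\xi+uk)\cdot v_j^s}\,k\cdot dW_j^s .\nonumber
\end{gather}

\begin{lemma}\label{lem:short}
There is an event $\Omega$, of probability tending to one, on which $|S^t(k,\xi)|\le N^{-1/3}$ whenever $k\ne0$ and $t,|k|,|\xi|\le N$. Moreover, if $\bu$ is smooth and admissible, with range $r\in[N^{-1/10},1]$, then
\begin{equation}\label{eq:short}
\E\Big[\indic_\Omega\sup_{t\le N}\Big|\int_0^t\div\bu\,ds\Big|\Big]\le\CN\sqrt r .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:fisher}, we may require $\sup_tm^t\le\CN$ on $\Omega$. Stop the stochastic integrals when this bound fails. Both terms of $S^t(k,\xi)$ are sub-Gaussian with variance parameter $C/N$. Their increments are sub-Gaussian with parameter $N^C(|t-t'|+|\xi-\xi'|)$. Chaining and a union bound over $k$ prove the first assertion.

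The same argument applies to the initial term and the stochastic convolution for the equation
\[
d\rho_k=-\gamma\rho_k\,dt-\frac\ii N\sum_je^{-\ii k\cdot x_j}\,k\cdot(v_j\,dt+\sqrt{2\sigma}\,dW_j).
\]
We may thus require $|\rho_k^t|\le\CN/|k|+N^{-1/3}$ on $\Omega$, for $t\le N$ and $0<|k|\le N$. Expanding a bump function in Fourier series, we see that on $\Omega$ no ball of radius $2r$ ever contains more than $\CN rN$ particles.

Let $n_j$ count the other particles in $B(x_j,2r)$. In the notation of Lemma \ref{lem:hardy} on the torus, $\|\indic_{B(x_j,2r)}(x_n)\Psi\|^2\le Cr^3\|\Psi\|^2+2\|q_n\Psi\|^2$. Hence $\E n_j\le C(Nr^3+I)$. Now freeze $V_N$, $x_j$, the labels of the particles in the ball, and the positions outside it. Lemma \ref{lem:hardy} in the ball gives
\[
N^4\,\E\big[\indic_{n_j\le\CN rN}|\bu_j|^2\big]\le Cr^{-2}(Nr^3+I)+\CN rNI\le\CN rN(1+I).
\]
Therefore $\E[\indic_\Omega\int_0^N|\bu|^2]\le\CN r/N$. In Lemma \ref{lem:rev}, the first term is then bounded by $\CN\sqrt r$, by Cauchy--Schwarz and \eqref{eq:fisher}. The second is bounded by $\CN N^{-1/2}$, by \eqref{eq:u2}.
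\end{proof}

\subsection{Persistence of homogeneity}
We now bound the nonzero Fourier modes at every time, and not only on average. As in the theory of Landau damping \cite{MV}, the linear part is a Volterra equation. Its kernel is
\begin{equation}\label{eq:K}
K(u)\coloneqq\hat\g(k)|k|^2u\,e^{-\gamma u}\hat\nu(uk)\indic_{u\ge0}.
\end{equation}

\begin{lemma}\label{lem:res}
If a probability measure $\nu$ satisfies \eqref{eq:margin}, then $\delta+K$ has a convolution inverse $Q=\delta+q$, with $|q(u)|\le\CN e^{-3\gamma u/4}\indic_{u\ge0}$.
\end{lemma}
\begin{proof}
The function $K_1=e^{3\gamma u/4}K$ is bounded by $\CN$ in $L^2\cap L^\infty$. Write $\tilde K_1(z)=\int e^{\ii zu}K_1(u)\,du$. For $\Im z\ge0$ we have $1+\tilde K_1(z)=\ep_k(z/|k|+\ii\sigma|k|/4)$. By the Paley--Wiener theorem, $-\tilde K_1/(1+\tilde K_1)=\tilde q_1$ with $\|q_1\|_{L^2(\R_+)}\le\CN$. Then $q_1=-K_1-K_1*q_1$ is bounded by $\CN$, and we take $q=e^{-3\gamma u/4}q_1$.
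\end{proof}

\begin{prop}\label{prop:hom}
On an event $\Omega'\subset\Omega$ of probability tending to one, for all $s\le t\le t_*$, $k\ne0$, and $\xi$,
\begin{equation}\label{eq:hom}
|\hat\mu^t(k,\xi)|\le\CN N^{-1/20}\jp{k,\xi},\qquad|\hat\nu_N^t(\xi)-\hat\nu_N^s(\xi)|\le\CN N^{-1/20}|\xi|(1+t-s).
\end{equation}
\end{prop}
\begin{proof}
Take $r=N^{-1/10}$ and $w_l\coloneqq|l|^{-1}\jp{rl}^{-10}$. Fix a radial $\chi_0\in C_c^\infty(B_2;[0,1])$ equal to one on $B_1$. Set
\[
U\coloneqq\frac1{N^2}\sum_{j\ne n}\frac{\chi_0((x_j-x_n)/r)}{|x_j-x_n|^2},\qquad Y\coloneqq U+\sum_{l\ne0}w_l|\rho_l| .
\]
For a function $\varphi$ of time, let $[\varphi]_t\coloneqq\int_0^te^{-\sigma(t-s)/2}|\varphi^s|\,ds$. We estimate $M=M(t)\coloneqq\sup_{s\le t}[Y]_s$, working on $\Omega$.

Splitting $\g_*=\g_r+(\g_*-\g_r)$ gives
\begin{equation}\label{eq:split}
\Ec(k,\xi)=-\ii\sum_{l\ne0}l\,\hat\g_r(l)\,\rho_l\,\hat\mu(k-l,\xi)+O(U).
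\end{equation}
In particular $|\Ec|\le\CN Y$. From \eqref{eq:duh} and $\partial_t\hat\nu_N=-\ii\xi\cdot\Ec(0,\xi)$, we obtain
\begin{equation}\label{eq:byM}
\begin{aligned}
|\hat\mu^t(k,\xi)|&\le N^{-1/3}+(|k|+|\xi|)/N+\CN\jp\xi M\qquad(k\ne0),\\
|\hat\nu_N^t(\xi)-\hat\nu_N^s(\xi)|&\le\CN|\xi|(1+t-s)M .
\end{aligned}
\end{equation}

\emph{The density modes.} Fix $0<t\le t_*$, and define $K$ using $\nu=\nu_N^t$. On $[0,t]$, write \eqref{eq:duh} at $\xi=0$ as $\rho_k+K*\rho_k=F_k$. Lemma \ref{lem:res} gives $[\rho_k]_t\le\CN[F_k]_t$. We bound the contributions of the three parts of $F_k$ to $\sum_kw_k[F_k]_t$. The modes $|k|>N$ are negligible, since $|\rho_k|\le1$.

The first part is $S(k,0)$. As $\sum w_k\le Cr^{-2}$, it contributes $\CN N^{-2/15}$.

The second part is the difference between $K*\rho_k$ and the term $l=k$ of \eqref{eq:split}. By \eqref{eq:gr} and \eqref{eq:byM}, it acts on $\rho_k^s$ through a kernel bounded by
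\[
\CN|k|^2ue^{-\gamma u}\big(r^2+u|k|(1+t-s)M\big).
\]
We have $\int_0^te^{-\sigma(t-s)/2}(1+t-s)Y^s\,ds\le\CN M$. So this part contributes $\CN(r^2+M)M$.

The third part comes from the terms $l\ne k$ and from $O(U)$. Here
\[
\int_0^\infty u|k|\jp{uk}e^{-\gamma u/2}du\le\CN|k|^{-3},\qquad\sum_kw_k|k|^{-3}\le C,
\]
uniformly in $r$. By \eqref{eq:byM}, the contribution is $\CN(M^2+N^{-1/3}M+r^{-5}/N+[U]_t)$. Altogether,
\begin{equation}\label{eq:modes}
\sum_kw_k[\rho_k]_t\le\CN\big(M^2+[U]_t+N^{-2/15}\big).
\end{equation}

\emph{The close pairs.} Let $\bu_j=N^{-2}\sum_{n\ne j}\beta(x_j-x_n)$, where $\beta(x)=\chi_0(x/r)x/|x|^2$. This field is admissible with range $r$. By Hardy's inequality, $\int_0^N\E|x_j-x_n|^{-2}<\infty$. So \eqref{eq:short} extends to $\bu$, upon replacing $|x|^2$ by $|x|^2+\eta$ and letting $\eta\to0$. By Markov's inequality, $\sup_t|\int_0^t\div\bu|\le\CN\sqrt r$ on an event $\Omega'\subset\Omega$ of probability tending to one.

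With the test function $\chi_1(x)\coloneqq-x\cdot\nabla\chi_0/|x|^2$, which vanishes near $0$, we have
\[
U=\div\bu+\frac1{N^2r^2}\sum_{j,n}\chi_1\Big(\frac{x_j-x_n}r\Big)\le\div\bu+Cr+C\sum_{l\ne0}w_l|\rho_l|^2 .
\]
Integrating by parts in time and using \eqref{eq:byM}, we get $[U]_t\le\CN(\sqrt r+M^2)$ on $\Omega'$.

Together with \eqref{eq:modes}, this shows that $M\le\CN(M^2+N^{-1/20})$ on $[0,t_*]$. The function $M$ is continuous and $M(0)=0$. For small $a$ it follows that $M\le\CN N^{-1/20}$, and \eqref{eq:byM} gives \eqref{eq:hom}.
\end{proof}

\section{The collision operator}\label{sec:avg}
\subsection{Lenard's equation}
Fix $k\ne0$ and write $c=\hat\g(k)$. The pair correlations enter through
\[
G_k^t(\xi)\coloneqq N\hat\mu^t(k,\xi)\,\overline{\rho_k^t}.
\]
We will show that short time averages of $G_k$ nearly solve $R[\nu_N,G]=0$, where
\begin{equation}\label{eq:R}
\begin{aligned}
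R[\nu,G](\xi)\coloneqq G(\xi)-\hat\nu(\xi)+c\int_0^\infty e^{-2\gamma u}\Big(&k\cdot(\xi+uk)\,\hat\nu(\xi+uk)\,\overline{G(uk)}\\
&+|k|^2u\,\overline{\hat\nu(uk)}\,G(\xi+uk)\Big)du .
\end{aligned}
\end{equation}
For $\gamma=0$ this is the equation solved by Lenard \cite{Len}. The following quantitative version of his computation is proved in the appendix.

\begin{lemma}\label{lem:lenard}
Let the probability measure $\nu$ satisfy \eqref{eq:margin}. There is a function $G_k[\nu]$, bounded by $\CN\jp{k,\xi}^2$, such that for all bounded continuous $G$, with $R=R[\nu,G]$,
\begin{equation}\label{eq:stab}
|G(\xi)-G_k[\nu](\xi)|\le\CN\jp{k,\xi}^2\Big(|R(\xi)|+\int_0^\infty e^{-\gamma u}\big(|R(\xi+uk)|+|R(uk)|\big)du\Big).
\end{equation}
Moreover, let $\varphi=e^{-\ii\xi\cdot v}$, and let $\Ac,\Dc$ be the profiles of $\nu$ at $(\omega,c,y)=(k/|k|,\hat\g(k),\sigma|k|)$. Then, with $\partial_\omega=\omega\cdot\nabla$,
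\begin{equation}\label{eq:ident}
\frac{k\cdot\xi}2\big(G_k[\nu]-G_{-k}[\nu]\big)(\xi)=\pi c|k|\int\Big(\partial_\omega\big(\Ac(\omega\cdot v)\partial_\omega\varphi\big)+\Dc(\omega\cdot v)\partial_\omega\varphi\Big)d\nu .
\end{equation}
\end{lemma}

Let $T_1\coloneqq N^{1/40}$, and for $t\ge T_1$ write $\{\varphi\}^t\coloneqq T_1^{-1}\int_{t-T_1}^t\varphi^s\,ds$. Define the seminorm
\[
\|\varphi\|_*\coloneqq\E\Big[\indic_{\Omega'}\int\indic_{T_1\le t\le t_*}|\varphi^t|\,dt\Big].
\]

\begin{lemma}\label{lem:avg}
For all $k\neq0$ and $\xi$,
\[
N^{-1}\big\|\{G_k(\xi)\}-G_k[\nu_N](\xi)\big\|_*\le\CN N^{-1/80}\jp{k,\xi}^C.
\]
\end{lemma}
\begin{proof}
For $\zeta\in\R^3$, set
\[
\bu_j\coloneqq-\frac{\ii\zeta}{N^2}\sum_{n\ne j}e^{-\ii\zeta\cdot v_n}\Big(e^{-\ii k\cdot x_n}\g_*(x_n-x_j)-\hat\g_*(k)e^{-\ii k\cdot x_j}\Big).
\]
The field $\bu/(\CN\jp\zeta)$ is admissible. Direct computation gives
\begin{equation}\label{eq:ito}
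d\hat\mu(k,\zeta)=\Big((k\cdot\nabla_\zeta-\gamma)\hat\mu(k,\zeta)-\hat\g_*(k)\,k\cdot\zeta\Big(\hat\nu_N(\zeta)\rho_k-\frac{\hat\mu(k,\zeta)}N\Big)+\div\bu\Big)dt+d\mathcal N(\zeta).
\end{equation}
The martingales $\mathcal N$ satisfy $d\langle\mathcal N(\zeta),\overline{\mathcal N(\zeta')}\rangle=\frac{2\gamma}N\hat\nu_N(\zeta-\zeta')\,dt$.

Apply It\^o's formula to the corrector
\[
Z\coloneqq\int_0^\infty e^{-2\gamma u}\,\hat\mu(k,\xi+uk)\,\overline{\hat\mu(k,uk)}\,du .
\]
The operators $k\cdot\nabla_\zeta-\gamma$ produce a total derivative in $u$, whose integral is $-G_k(\xi)/N$. The bracket produces $\hat\nu_N(\xi)/N$. Including the terms containing $\hat\nu_N\rho_k$, we find
\begin{equation}\label{eq:dZ}
dZ=-N^{-1}R[\nu_N^t,G_k^t](\xi)\,dt+\int_0^\infty e^{-2\gamma u}\,d\mathcal T_u\,du .
\end{equation}
Let $\Phi,\Phi'$ stand for the quantities $\hat\mu(k,\zeta)$ with $\zeta\in\{0,uk,\xi+uk\}$, or their conjugates. Then $d\mathcal T_u$ is a sum of terms of the three types
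\[
\Phi\div\bu\,dt,\qquad\Phi\,d\mathcal N,\qquad O(N^{-1})\,\Phi\Phi'\,dt,
\]
and their conjugates. The last type includes the replacement of $\hat\g_*(k)$ by $c$.

Integrate \eqref{eq:dZ} over $[t-T_1,t]$, divide by $T_1$, and take $\|\cdot\|_*$. In the following bounds we omit factors $\CN\jp{k,\xi,u}^C$.
\begin{itemize}
\item By \eqref{eq:fisher}, the increment of $Z$ contributes $1/T_1$, and terms of the third type contribute $1/N$.
\item Suppose a process satisfies $\E|\Mc^t-\Mc^s|^2\le\int_s^tp$. By Cauchy--Schwarz, its increments contribute $(NT_1^{-1}\int_0^Np)^{1/2}$. For terms of the second type, $\int_0^Np\le1/N$ by \eqref{eq:fisher}. So they contribute $T_1^{-1/2}$.
\item For the first type, apply Lemma \ref{lem:rev} to $\Phi\bu$. The martingale part contributes $T_1^{-1/2}$, by \eqref{eq:u2} and \eqref{eq:fisher}. The rest is $-\Phi\,\bu\cdot\nabla\log f_N-\nabla\Phi\cdot\bu$. We have $|\Phi|\le N^{-1/20}$ by \eqref{eq:hom}, and $|\nabla\Phi|\le N^{-1/2}$. Also $\int_0^N\E|\bu|^2\le1/N$ and $\int_0^NI\le N$. The contribution is $N^{-1/20}+N^{-1/2}$.
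\end{itemize}
Hence $N^{-1}\|\{R[\nu_N,G_k](\xi)\}\|_*\le\CN N^{-1/80}\jp{k,\xi}^C$.

By \eqref{eq:hom}, $\hat\nu_N(\zeta)$ varies by at most $\CN N^{-1/40}|\zeta|$ on $[t-T_1,t]$. By \eqref{eq:fisher}, $N^{-1}\int_0^N\E|G_k(\zeta)|\le\CN$. So the same bound holds for $R[\nu_N^t,\{G_k\}^t](\xi)$. Now apply \eqref{eq:stab}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
The second bound in \eqref{eq:approx} is contained in \eqref{eq:hom}. For the first, let $r=N^{-b_1}$, where $b_1\le1/10$ is a small absolute constant. Use \eqref{eq:slow} with $\varphi=e^{-\ii\xi\cdot v}$, and split $\g_*=\g_r+(\g_*-\g_r)$. This gives
\[
\hat\nu_N^t(\xi)-\hat\nu_N^0(\xi)=\frac1N\int_0^t\sum_{k\ne0}\hat\g_r(k)\,(k\cdot\xi)\,G_k^s(\xi)\,ds+\int_0^t\div\bu\,ds,
\]
where $\bu/(C\jp\xi)$ is admissible with range $r$. We make four replacements, measuring the errors by $\E[\indic_{\Omega'}\sup_{t\le t_*}|\cdot|]$.
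\begin{enumerate}
\item We drop the last integral, and replace $\nu_N^0$ by $f^0$. By \eqref{eq:short}, the error is $\CN\jp\xi\sqrt r$.
\item We replace $\int_0^tG_k$ by $\int_{T_1\wedge t}^t\{G_k\}$. After division by $N$, the error for each $k$ is at most $2T_1\sup|G_k|/N$. By \eqref{eq:hom}, this is at most $\CN N^{-3/40}\jp{k,\xi}^2$.
\item We replace the new integral by $\int_0^tG_k[\nu_N^s]\,ds$, using Lemma \ref{lem:avg}. After summation in $k$ with \eqref{eq:gr}, this step and the previous one cost $\CN r^{-C}N^{-1/80}\jp\xi^C$.
\item We group $k$ with $-k$, apply \eqref{eq:ident}, and replace $\hat\g_r$ by $\hat\g$. The functions $\Ac,\Ac',\Dc$ are bounded by $\CN/|k|$, since $y=\sigma|k|$. The error is at most $\CN\jp\xi^2\sum_k\min(r^2,|k|^{-2})|k|^{-2}\le\CN\jp\xi^2r$.
\end{enumerate}
By \eqref{eq:Q} and \eqref{eq:mN}, what remains on the right is the Fourier transform of $\frac\Lambda N\int_0^t\Qc_{\m_N}[\nu_N^s]\nu_N^s\,ds$. Let $\mathcal R^t$ be the expression inside the norm in \eqref{eq:approx}. For $b_1$ small, we have shown that
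\[
\E\Big[\indic_{\Omega'}\sup_{t\le t_*}|\hat{\mathcal R}^t(\xi)|\Big]\le\CN N^{-b_1/2}\jp\xi^C .
\]
The bounds on the profiles also give $|\hat{\mathcal R}^t(\xi)|\le\CN\jp\xi^2$. Splitting the frequency integral at $|\xi|=L$, we find
\[
\E\Big[\indic_{\Omega'}\sup_{t\le t_*}\|\mathcal R^t\|_{H^{-4}}^2\Big]\le\CN\big(N^{-b_1/2}L^C+L^{-1}\big).
\]
Choose $L$ to be a small power of $N$, then $b$ small, and finally $a$ small. Markov's inequality and Remark \ref{rem:reg} complete the proof. \qed

\appendix
\section{Solution of Lenard's equation}
We prove Lemma \ref{lem:lenard} by Wiener--Hopf factorization. For functions on $\R$, write $h^\dagger(s)\coloneqq\overline{h(-s)}$ and $\tilde h(z)\coloneqq\int e^{\ii zs}h(s)\,ds$. Let $K$ and $Q$ be as in Lemma \ref{lem:res}. Define the following functions for $s\ge0$, and extend them by zero:
\begin{gather*}
\Gamma_\xi(s)\coloneqq e^{-\gamma s}G(\xi+sk),\qquad n_\xi(s)\coloneqq e^{-\gamma s}\hat\nu(\xi+sk),\\
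r_\xi(s)\coloneqq e^{-\gamma s}R(\xi+sk),\qquad L_\xi(s)\coloneqq c\,k\cdot(\xi+sk)\,n_\xi(s).
\end{gather*}
Note that $L_0=K$. Evaluated at $\xi+sk$, definition \eqref{eq:R} reads
\begin{equation}\label{eq:WH}
(\delta+K^\dagger)*\Gamma_\xi+L_\xi*\Gamma_0^\dagger=n_\xi+r_\xi\qquad\text{on }[0,\infty).
\end{equation}

For $\xi=0$, the left side is invariant under $\dagger$. It therefore equals $n_0+n_0^\dagger+r_0+r_0^\dagger$ almost everywhere on $\R$. Convolve with $Q*Q^\dagger$. The left side becomes $Q*\Gamma_0+(Q*\Gamma_0)^\dagger$, and these two terms are supported on opposite half-lines. Hence, on $(0,\infty)$,
\[
Q*\Gamma_0=\mathsf s+Q*Q^\dagger*(r_0+r_0^\dagger),\qquad\mathsf s\coloneqq Q*Q^\dagger*(n_0+n_0^\dagger).
\]
The term containing $r_0$ has $L^1$ norm at most $\CN\|r_0\|_{L^1}$.

For general $\xi$, convolve \eqref{eq:WH} with $Q^\dagger$ and evaluate at $0$. This uses only the values on $[0,\infty)$, and gives
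\[
G(\xi)=\int_{[0,\infty)}(n_\xi+r_\xi)\,d\overline Q-\int_0^\infty L_\xi\,\overline{Q*\Gamma_0}\,ds .
\]
We define
\[
G_k[\nu](\xi)\coloneqq\int_{[0,\infty)}n_\xi\,d\overline Q-\int_0^\infty L_\xi\,\overline{\mathsf s}\,ds .
\]
Since $|L_\xi|\le\CN\jp{k,\xi}^2$, both the bound on $G_k[\nu]$ and \eqref{eq:stab} follow.

It remains to check \eqref{eq:ident}. Put $e(v)\coloneqq\ep_k(\omega\cdot v+2\ii y)$ and $\Sigma(v)\coloneqq\int_0^\infty e^{(\ii k\cdot v-\gamma)s}\mathsf s(s)\,ds$. We have $\tilde Q(k\cdot v+\ii\gamma)=1/e(v)$. With $\varphi=e^{-\ii\xi\cdot v}$, the definition becomes
\[
G_k[\nu](\xi)=\int\Big(\frac\varphi{\bar e}-\ii c\,k\cdot\nabla(\overline\Sigma\varphi)\Big)d\nu .
\]
Multiply by $k\cdot\xi$ and use $(k\cdot\xi)\varphi=\ii k\cdot\nabla\varphi$. Changing $k$ into $-k$ conjugates both $e$ and $\Sigma$. The left side of \eqref{eq:ident} is therefore
\[
\int\Big(-\frac{\Im e}{|e|^2}\,k\cdot\nabla\varphi+c\,k\cdot\nabla\big(\Re\Sigma\ k\cdot\nabla\varphi\big)\Big)d\nu .
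\]
By \eqref{eq:eps}, $\Im e=-\pi c(P_{2y}*\nu_\omega)'(\omega\cdot v)$. So the first coefficient is $\pi c\,\Dc(\omega\cdot v)$. Finally,
\[
\tilde{\mathsf s}(|k|u)=\frac{2\pi}{|k|}\,\frac{P_y*\nu_\omega(u)}{|\ep_k(u+\ii y)|^2},\qquad
2\Re\Sigma(v)=\int_\R e^{\ii sk\cdot v-\gamma|s|}\mathsf s(s)\,ds=(P_\gamma*\tilde{\mathsf s})(k\cdot v).
\]
Thus $\Re\Sigma=\pi|k|^{-1}\Ac(\omega\cdot v)$, which proves \eqref{eq:ident}. \qed

\end{document}
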